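\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\K{\mathbb K}
\def\V{\mathbb V}
\def\kk{\mathbf k}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\def\cR{\mathcal R}
\def\cO{\mathcal O}
\def\cB{\mathcal B}
\def\ff{\mathbf f}
\def\fw{\mathfrak w}
\def\sP{\mathsf P}
\def\sE{\mathsf E}
\def\se{\mathsf e}
\def\pp{\mathsf p}
\def\om{\overline{\mathscr M}}
\def\ev{\mathrm{ev}}
\def\la{\langle}
\def\ra{\rangle}
\def\step#1{\smallskip\noindent{\em #1}}
\allowdisplaybreaks

\begin{document}

\title[Blowup correspondence and the conifold gap]
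{Blowup correspondence of higher genus Gromov--Witten invariants and the conifold gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Calabi--Yau threefold which is a smooth anticanonical divisor in a Fano fourfold $Y$, and let $W$ be the blowup of $Y\times\C$ along $X\times\{0\}$. We show that the Gromov--Witten theory of $X$, in all genera, is an algebraic direct summand of the equivariant theory of $W$. As applications we prove two predictions of higher genus mirror symmetry for every such $X$: the Feynman rule of Bershadsky--Cecotti--Ooguri--Vafa with rational ambiguity, and the conifold gap of Huang--Klemm--Quackenbush, including its leading coefficient. The quintic threefold is the simplest case.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question of Gromov--Witten theory is how the invariants change under a blowup. For a divisor $X\subset Y$, Maulik--Pandharipande \cite{MP} used the degeneration to the normal cone to compare the invariants of $Y$, of $X$ and of the pair. One of their aims was to compute the quintic threefold in every genus. Hu--Li--Ruan \cite{HLR} extended the comparison to symplectic blowups, and Chen--Du--Hu \cite{CDH} to weighted blowups of orbifolds. Each of these blowup correspondences is an infinite triangular system of linear equations. Such a system transports the nonvanishing of an invariant, and hence uniruledness. It does not describe the generating functions.

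For a Calabi--Yau threefold there are precise predictions about these functions. Bershadsky--Cecotti--Ooguri--Vafa \cite{BCOV} predicted that the genus $g$ potential is a sum over Feynman graphs, built from lower genus data, plus a rational function on the mirror moduli space. Yamaguchi--Yau \cite{YY} and Alim--L\"ange \cite{AL} deduced that all the potentials lie in one finitely generated ring. The main tool for fixing the rational function is a second prediction. Ghoshal--Vafa \cite{GV} found the leading pole of the potential at a conifold point, and Huang--Klemm--Quackenbush \cite{HKQ} conjectured that no other pole occurs:
\begin{equation}\label{E gap}
F_g=\frac{B_{2g}}{2g(2g-2)}\,t^{2-2g}+O(1),\qquad g\geq2 .
\end{equation}
Here $t$ is the vanishing period and $B_{2g}$ is the Bernoulli number. This is the {\em conifold gap conjecture}.

For the quintic, genus one was computed by Zinger \cite{Zi}. Finite generation and the Feynman rule, or the holomorphic anomaly equations, were obtained by Chang--Guo--Li \cite{CGL1,CGL2} and Guo--Janda--Ruan \cite{GJR}, using moduli spaces of maps with fields. Lei \cite{Lei} treated three further one-parameter hypersurfaces. Brini \cite{Bri} proved the gap for local $\mathbb P^2$. Liu--Ruan \cite{LR} showed that the quintic is determined up to genus $53$ if the gap is assumed. We do not know of an earlier proof of the gap in all genera for a compact threefold.

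In this paper we prove both predictions whenever $X$ is a smooth anticanonical divisor in a smooth Fano fourfold $Y$. The Picard rank is arbitrary, and $Y$ need not be toric or have semisimple quantum cohomology.

\subsection{Rationality of the higher genus potentials}

Put $L=-K_Y$, and let $U(q)$ be small quantum multiplication by $L$ on $H^*(Y)$, where $q\in H^2(Y;\C^*)$. The genus zero invariants of $X$ are encoded in a period vector $\varpi(q,s)$ with values in the symplectic vector space $V\cong H^{\ev}(X)$, see \eqref{E Pi}. It continues analytically over
\[
\cB=\{(q,s)\in H^2(Y;\C^*)\times\C\mid \det(s-U(q))\neq0\}.
\]
For the quintic the usual mirror coordinate is $q/s^5$.

A {\em frame} $\fw=(\pp\subset P)$ is a line in a Lagrangian subspace of $V$. It may vary with $(q,s)$. It is {\em rational} if $\pp$ and $P$ are spanned by $\C(q,s)$-linear combinations of derivatives of $\varpi$. A frame determines propagators, and the Feynman rule with these propagators turns the Gromov--Witten potentials into functions $F^\fw_g$ (see \S\ref{S frames}). This is the formulation of Aganagic--Bouchard--Klemm \cite{ABK} and Coates--Iritani \cite{CI}. Its relation to the original rule of \cite{BCOV} is explained in \cite{CI,CGL2}. A constant frame is {\em adapted} at a point if $\varpi$ modulo $P$ is a holomorphic coordinate system there, and $\la\pp,\varpi\ra\neq0$.

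\begin{theorem}[Theorems \ref{T rational} and \ref{T shape}]\label{T A}
Let $g\geq2$.
\begin{enumerate}
\item If $\fw$ is rational, then $F_g^\fw$ is a rational function of $(q,s)$.
\item If $\fw$ is constant, then $F^\fw_g$ continues meromorphically to the universal cover of $\cB$, and it is holomorphic wherever $\fw$ is adapted.
\end{enumerate}
\end{theorem}

Finite generation and the holomorphic anomaly equations follow from (1), see Remark \ref{R YY}.

\subsection{The conifold gap}

A {\em conifold point} of a branch of $\varpi$ is a singular point $(q,s)$ of that branch at which $s$ is a simple eigenvalue of $U(q)$. There is then a distinguished period $t$ which vanishes on the discriminant. We normalize it, up to sign, so that the Yukawa coupling is $dt^3/t$ plus a holomorphic tensor. Equivalently, the singular part of the prepotential is $\frac12t^2\log t$.

\begin{theorem}[Theorems \ref{T shape} and \ref{T coefficient}]\label{T B}
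Let $\fw$ be adapted at a conifold point. Then the functions
\[
F_1^\fw+\frac1{12}\log t\qquad\text{and}\qquad
F_g^\fw-\frac{B_{2g}}{2g(2g-2)}\,t^{2-2g}\quad(g\geq2)
\]
are holomorphic at that point.
\end{theorem}

For the quintic the eigenvalues of $U(q)$ are the five values of $5q^{1/5}$, so $q/s^5=5^{-5}$ is a conifold point. Adapted frames exist there because the local exponents are $0,1,1,2$. Thus Theorem \ref{T B} contains \eqref{E gap} for the quintic. We make no claim about the poles at multiple eigenvalues.

\subsection{The blowup correspondence}

Both theorems come from the total space $W$ of the degeneration to the normal cone. It has a $\C^*$-action with fixed locus $X\sqcup Y$, and its equivariant invariants are polynomials in one of the Novikov variables. We show that its theory is the direct sum of an $X$-part and a $Y$-part, and that this decomposition is defined over rational functions of that variable (Theorem \ref{T corr}). At a conifold point the $X$-part collides with a rank one summand of the $Y$-part, while the theory of $W$ stays regular. The gap expresses the cancellation of their poles.

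Localization on this blowup was used for higher genus invariants of hypersurfaces by Fan--Lee \cite{FL}, and for the genus zero blowup formula by Iritani \cite{Ir}. The idea of placing a Calabi--Yau theory inside a polynomial cohomological field theory is due to Chang--Guo--Li \cite{CGL1}. The cancellation of poles along a discriminant was used by Janda \cite{Ja} to find tautological relations.

\section{Gromov--Witten theory and Givental's formalism}

\subsection{Correlators}

Let $H$ be the state space of an ordinary, twisted or equivariant Gromov--Witten theory, with its Poincar\'e pairing. Odd classes are included and Koszul signs are understood. The degree of a class means half of its real degree, and $\deg z=1$. On $\cH=H((z))$, completed in the Novikov variables, we use the pairing $(f,g):=(f(-z),g(z))$. We write $[f]_+$ for the part of $f$ with nonnegative powers of $z$.

The fundamental solution is the isometry $M_\tau$ of $\cH$ defined by
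\[
(M_\tau a,b)=(a,b)+\Big\la\!\!\Big\la a,\frac b{z-\psi}\Big\ra\!\!\Big\ra_\tau,\qquad a,b\in H.
\]
In this formula the Poincar\'e pairing is extended linearly in $z$, and the double bracket is the sum of genus zero invariants with any number of extra insertions of $\tau$. We have $z\partial_aM_\tau=M_\tau\circ(a*_\tau)$. For dual bases $\phi_i,\phi^i$ of $H$,
\begin{equation}\label{E two-point}
\sum_i\frac{M_\tau\phi_i(z)\otimes M_\tau\phi^i(w)-\phi_i\otimes\phi^i}{z+w}
=\sum_{i,j}\Big\la\!\!\Big\la\frac{\phi_i}{z-\psi},\frac{\phi_j}{w-\psi}\Big\ra\!\!\Big\ra_\tau\,\phi^i\otimes\phi^j .
\end{equation}

Regard the descendent potential $\mathcal F_g(\mathbf t)$ as a function of $z+\mathbf t(-z)$. The graph of $d\mathcal F_0$ is Givental's cone $\cL\subset\cH$ \cite{Gi2}. Its points have the form $\ff=zM_\tau v$ with $v\in H[[z]]$, and the tangent space at $\ff$ is $T=M_\tau H[[z]]$. For $f_i\in T$ and $2g-2+n>0$, the {\bf correlator}
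\[
\la f_1,\ldots,f_n\ra_g
\]
at $\ff$ is the derivative of $\mathcal F_g$ at $[\ff]_+$ in the directions $[f_i]_+$. At $\ff=zM_\tau1$ the correlators of the vectors $M_\tau\phi\,(-z)^k$ are the ancestor invariants \cite[Appendix 2]{CG}. A correlator vanishes if $f_i\in z^{k_i}T$ and $\sum k_i>3g-3+n$. The dilaton equation reads
\begin{equation}\label{E dilaton}
\la\ff,f_1,\ldots,f_n\ra_g=(2-2g-n)\la f_1,\ldots,f_n\ra_g .
\end{equation}
These notions make sense for every cohomological field theory (CohFT) with flat unit, and they commute with extension of scalars.

\subsection{Splittings and the Feynman rule}

\begin{defn}
A {\bf splitting} of $T$ is a submodule $A\subset T$ over the ground ring, compatible with parity, which maps isomorphically onto $T/zT$ and on which the pairing does not depend on $z$. The standard splitting is $M_\tau H$.
\end{defn}

If $A,A'$ are splittings with dual bases $a_i,a^i$ and $a'_i,a'^i$, their {\bf propagator} is
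\begin{equation}\label{E prop}
\sE=\sum_i\frac{a_i'(z)\otimes a'^i(w)-a_i(z)\otimes a^i(w)}{z+w}\in T\widehat\otimes T .
\end{equation}
We attach the correlators above to the standard splitting. Correlators in other splittings are defined by the {\bf Feynman rule}: $\la f_1,\ldots,f_n\ra^{A'}_g$ is the sum over stable graphs of type $(g,n)$, weighted by $1/|\mathrm{Aut}|$, with the $f_i$ on the legs, $\sE$ on the edges and $\la\cdots\ra^A$ at the vertices. We use the following standard facts; see \cite{Gi1,CI,PPZ} for the first two.

\begin{itemize}
\item[(F1)] The Feynman rule is transitive and preserves \eqref{E dilaton}. It is the numerical form of the $R$-matrix action on CohFTs.
\item[(F2)] Extend a splitting $A$ at $\ff$ to the nearby points of $\cL$ by $T'\cap A[z^{-1}]$, where $T'$ is the tangent space. The resulting correlators are the derivatives, in linear coordinates on $\cH/z^{-1}A[z^{-1}]$, of Givental's transforms of the potentials $\mathcal F_g$.
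\item[(F3)] (Quantum Riemann--Roch \cite{CG}.) Twist a theory by the inverse equivariant Euler class of a bundle with Chern roots $x_j$. The twisted cone, with its correlators in all splittings, is the image of the untwisted one under an isometry $\prod_j\Delta(x_j)$. Here $\Delta(x)$ is a suitably normalized Stirling series of $z^{x/z}\Gamma(1+x/z)$. By the string equation, scalar factors $e^{c/z}$ may be omitted.
\end{itemize}

\begin{lemma}\label{L linear}
\begin{enumerate}
\item If $a\in A\cap A'$, then pairing either factor of $\sE$ with $a$ gives zero.
\item Let $B\subset T$ be an even submodule over the ground ring which maps isomorphically onto a direct summand of $T/zT$, and on which the pairing does not depend on $z$. Then $B$ lies in a splitting.
\item Let $\nabla$ be the quantum connection along a derivation $\partial$, so that $\nabla(cf)=z\partial(c)f+c\nabla f$. A $\nabla$-invariant decomposition of $T/zT$ with coprime characteristic polynomials lifts uniquely to a $\nabla$-invariant decomposition of $T$. The lift is orthogonal.
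\end{enumerate}
\end{lemma}

\begin{proof}
For (1), both terms of \eqref{E prop} give $a(w)$. For (2), choose a linear section of $T\to T/zT$ whose image contains $B$. The first nonconstant coefficient of its Gram form vanishes on $B\times B$. It is therefore the (skew-)symmetrization of a form which vanishes when the first argument is in $B$. As the pairing is perfect, we can remove this coefficient by changing the section on a complement of $B$, and then repeat. Part (3) is the usual formal splitting lemma. At each order in $z$ one solves a Sylvester equation, which has a unique solution by coprimality.
\end{proof}

\subsection{Decomposition of cohomological field theories}

We need to split off a summand of a CohFT which need not be semisimple. Let $\Omega$ be a CohFT with flat unit over an algebraically closed field $K$ of characteristic zero. Suppose that its Frobenius algebra is a product $H_1\times H_2$. By Lemma \ref{L linear}(3), the big quantum connection gives an orthogonal decomposition $T=T_1\oplus T_2$. We call a list of inputs {\em mixed} if both summands occur in it.

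\begin{proposition}\label{P split}
In a splitting $A_1\oplus A_2$ with $A_i\subset T_i$, all classes of the CohFT with mixed inputs vanish.
\end{proposition}

The proof is modelled on the contractibility of the Ran space \cite{BD}.

\begin{proof}
We write $\Omega$ for the CohFT in the given splitting.

\step{Step 1: Genus zero.} The decomposition extends to a flat decomposition over the formal neighborhood of the origin of $H$. So every tangent space of $\cL$ is the direct sum of its intersections with $T_1[z^{-1}]$ and $T_2[z^{-1}]$. Hence the mixed second derivatives of the genus zero potential vanish, and so do all mixed integrals over $\om_{0,n}$. Boundary strata span the homology of $\om_{0,n}$. By the gluing axiom the mixed genus zero classes vanish.

\step{Step 2: Descent.} Suppose that some mixed class is nonzero, and let $k$ be the least real cohomological degree in which this happens. Then $k>0$. Let $\Xi\neq0$ be the degree $k$ part of $\Omega_{g,n}(v_1,\ldots,v_n)$, where $v_1\in A_1$ and $v_2\in A_2$. Let $e\in A_1$ be the unit of $H_1$, and let $\Xi_m$ be the degree $k$ part of $\Omega_{g,n+m}(v_1,\ldots,v_n,e,\ldots,e)$. Let $\pi:C\to\om_{g,n}$ be the universal curve and $C^m$ its fiber power. We claim that $\Xi_m$ is pulled back under the surjection $\om_{g,n+m}\to C^m$.

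The weight spectral sequence of a proper hypercover degenerates at $E_2$ \cite[\S8]{De}. So it is enough to prove $h_1^*\Xi_m=h_2^*\Xi_m$ whenever $h_1,h_2$ map a smooth connected projective variety to $\om_{g,n+m}$ and agree on $C^m$. After a generically finite cover, each $h_i$ factors through the gluing map of the dual graph of its generic curve. Every term in the gluing formula for $\Xi_m$ has a mixed vertex. By Step 1 and the choice of $k$, this vertex has positive genus and carries the whole degree $k$. The other vertices contribute the value of the topological field theory on the complementary surface. Now a point of $C^m$ determines the normalized components of positive genus, their special points, and the topological types of their complements. So the two pullbacks agree.

\step{Step 3: Vanishing.} Let $\tilde\Xi\in H^k(C^m)$ pull back to $\Xi_m$, and let $\sigma_1,\sigma_2$ be the first two sections of $\pi$. Each section $(\sigma_{i_1},\ldots,\sigma_{i_m})$ of $C^m$ lifts to $\om_{g,n+m}$ by attaching fixed rational tails. Since $e\cdot v_1=v_1$ and $e\cdot v_2=0$, the pullback of $\tilde\Xi$ is $\Xi$ if all $i_j=1$, and zero otherwise. Thus
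\[
\Xi=(\sigma_1^*-\sigma_2^*)^{\otimes m}\,\tilde\Xi .
\]
The fibers of $\pi$ are connected, so $\sigma_1^*-\sigma_2^*:R\pi_*\Q\to\Q$ factors through $\tau_{\geq1}R\pi_*\Q$. The $m$-th tensor power of this complex has no hypercohomology below degree $m$. Taking $m>k$ gives $\Xi=0$, a contradiction.
\end{proof}

For $w=\sum_{k\geq0}w_kz^k$, let $F_g^{pt}(w)$ be the potential of a point at $zw$. Thus $F_1^{pt}=-\frac1{24}\log w_0$, and for $g\geq2$
\begin{equation}\label{E point}
F^{pt}_g(w)=w_0^{2-2g}\int_{\om_g}\exp\Big(\sum_{k\geq1} s_k\kappa_k\Big),\qquad
\exp\Big(-\sum_{k\geq1} s_kz^k\Big)=\frac{w(-z)}{w_0}.
\end{equation}

\begin{proposition}\label{P rank one}
Suppose that $\dim H_1=1$. Then $T_1$ has a generator $\se$ with $(\se,\se)=1$ and with the following properties.
\begin{enumerate}
\item In a splitting $K\se\oplus A_2$, the correlators on $T_1$ are those of a point at $zw$, where $w\se$ is the $T_1$-component of the unit.
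\item Suppose that a derivation $\partial$ of $K$ moves $\Omega$ along its Frobenius manifold. If $\nu$ is the eigenvalue of the corresponding $\nabla$ on $H_1$, then $\nabla\se=\nu\se$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{P split}, $T_1$ carries a rank one CohFT. By Teleman's classification \cite{Te} it comes from a topological field theory by a translation and an $R$-matrix. So for a suitable $\se$ its correlators are those of a point, at some point of the cone. The dilaton equation \eqref{E dilaton} determines this point, because no nonzero vector annihilates all the correlators of a point. This proves (1).

Every other generator of norm one is $\pm\exp(\sum a_kz^{2k-1})\se$. By Mumford's formula, passing to it inserts $\exp(\sum c_ka_k\,\mathrm{ch}_{2k-1}\mathbb E)$, where $\mathbb E$ is the Hodge bundle and $c_k\neq0$ (see \cite{CG}). The first nonzero $a_k$ changes the genus $k$ correlators, since $\mathrm{ch}_{2k-1}\mathbb E$ is then a nonzero multiple of $\lambda_k\lambda_{k-1}$, which has nonzero $\psi$-integrals. So (1) determines $\se$ up to sign. By (F2), property (1) persists at nearby points for the flat continuation of $\se$, with its scalar exponential factor removed. This continuation is therefore the Taylor expansion of $\se$ along $\partial$, which proves (2).
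\end{proof}

\section{Calabi--Yau threefolds and their periods}

From now on $X\subset Y$ is as in the introduction. By the Lefschetz theorems, $H^1(X)=0$ and $H^2(X)=H^2(Y)$, and $H^{\ev}(X)$ is generated by $H^2(X)$.

\subsection{Frames}\label{S frames}

Let $V$ be the degree one part of $\cH_X$. The even part of $\cH_X$ is $V((z))$, and $z^jV$ has degree $j+1$. For $a,b\in V$ we have $(a,b)=z^{-1}\la a,b\ra$, where $\la\,,\ra$ is a symplectic form. We absorb the Novikov variables of $X$ into $\tau$ by the divisor equation. The points
\[
\varpi=x^0zM_\tau1,\qquad x^0\neq0,\quad\tau\in H^2(X),
\]
form a Lagrangian cone $\mathcal C\subset V$. At such a point $\mathcal F_g=(x^0)^{2-2g}\sum_\beta N_{g,\beta}e^{\tau\cdot\beta}$ for $g\geq2$, where $N_{g,\beta}$ are the Gromov--Witten invariants of $X$. The even part of the tangent space of $\cL_X$ at $\varpi$ is
\begin{equation}\label{E Hodge}
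z^{-1}\C\varpi\ \oplus\ T_\varpi\mathcal C\ \oplus\ z\,\varpi^\perp\ \oplus\ z^2V[[z]],
\end{equation}
and the odd part is $H^3(X)[[z]]$. The {\bf Yukawa coupling} is the cubic form on $\mathcal C$ given by $\la\xi_1\varpi,\xi_2\varpi,\xi_3\varpi\ra_0$. Up to a fixed sign it equals $\la\xi_1\xi_2\varpi,\xi_3\varpi\ra$.

For a frame $\fw=(\pp\subset P)$ put
\[
\mathcal P_\fw=z^{-1}V[z^{-1}]\oplus\pp^\perp\oplus zP\oplus z^2\pp .
\]
We always assume that generically $P\cap T_\varpi\mathcal C=0$ and $\la\pp,\varpi\ra\neq0$. Then $T\cap\mathcal P_\fw$ is a splitting of \eqref{E Hodge}. Adding any splitting of the odd part, we get a splitting $A_\fw$ of $T$. The frame with $\pp=z^{-2}H^6$ and $P=z^{-1}H^4\oplus\pp$ gives the standard splitting.

\begin{defn}
For $g\geq2$, $F^\fw_g(\varpi)$ is the correlator $\la\ \ra_g^{A_\fw}$ at $\varpi$.
\end{defn}

It is homogeneous of degree $2-2g$. If $\fw$ is constant, (F2) gives
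\begin{equation}\label{E derivative}
\la\xi\varpi\ra_g^{A_\fw}=\xi F_g^\fw
\end{equation}
for every vector field $\xi$ on $\mathcal C$. For $g=1$ this defines $F_1^\fw$ up to a constant.

\begin{lemma}\label{L degree}
Let $\ff\in\cL_X$ be the sum of $\varpi\in\mathcal C$ and terms of degree greater than one, and let $T$ be its tangent space. Define $A_\fw$ at $\ff$ by the same formula.
\begin{enumerate}
\item The lowest degree terms of the elements of $T$ form the tangent space at $\varpi$.
\item Let $f_i\in T$ have only terms of degree at least $d_i$. Then $\la f_1,\ldots,f_n\ra_g^{A_\fw}=0$ if $\sum d_i>n$. If $\sum d_i=n$, it equals the correlator at $\varpi$ of the degree $d_i$ parts.
\end{enumerate}
\end{lemma}

\begin{proof}
The moduli space $\om_{g,n}(X,\beta)$ has virtual dimension $n$. This gives (2) for the standard splitting. It also gives (1), since $T$ is the graph of the Hessian of $\mathcal F_0$. The propagator from the standard splitting to $A_\fw$ has total degree at least two, and its degree two part is the propagator at $\varpi$. The odd part has degree at least three and so plays no role. Now (2) follows from the Feynman rule.
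\end{proof}

\subsection{Periods}

Write $M_0^Y=\sum q^\beta M_\beta$ and $U=\sum q^\beta U_\beta$, and put $d=L\cdot\beta$. Let $p_i$ be an integral basis of $H^2(Y)$, with $q^\beta=\prod q_i^{p_i\cdot\beta}$ and $q^{p/z}=\prod q_i^{p_i/z}$. For $k\in\mathbb Z$ set
\[
\Gamma_k(x)=\frac{\prod_{c\leq k}(x+cz)}{\prod_{c\leq0}(x+cz)} .
\]
For a homogeneous class $\phi\in H^{\ev}(Y)$ define
\begin{equation}\label{E Pi}
\Pi_\phi(q,s)=z\sum_\beta q^{\beta+p/z}s^{-1-d-L/z}\,\Gamma_d(L)\,M_\beta\phi\,\big|_X\ \in z^{\deg\phi}V,
\qquad\varpi=\Pi_1 .
\end{equation}
By the quantum Lefschetz theorem \cite{CG}, $\varpi$ parametrizes $\mathcal C$ near the large radius limit. Its derivatives span $V$. Under the scaling $(q^\beta,s)\mapsto(\rho^dq^\beta,\rho s)$ each $\Pi_\phi$ is multiplied by $\rho^{-1}$.

\begin{lemma}\label{L periods}
The series $\Pi_\phi$ converge for large $|s|$ and continue analytically along all paths in $\cB$. Let $u(q)$ be a simple eigenvalue of $U(q)$, and fix a branch of the $\Pi_\phi$ near a point with $s=u(q)$. Then there is a constant vector $\delta\in V$ such that at this point
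\begin{enumerate}
\item every $\Pi_\phi$ is holomorphic modulo $z^{\deg\phi}\delta$;
\item $\varpi=a\log a\cdot\delta+h$, where $h$ is holomorphic and $a$ is a local equation of $s=u(q)$;
\item if $\delta\neq0$, then $\la\delta,\varpi\ra$ is a nonzero constant multiple of $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $z=1$. For $m\geq\deg\phi$ put $\Pi^m_\phi=(-\partial_s)^{m-\deg\phi}\Pi_\phi$, extended linearly in $\phi$ over functions. The transform in \eqref{E Pi} turns multiplication by $q^\beta$ into $q^\beta(-\partial_s)^d$. It turns multiplication of the $\beta$-term by $L+d$ into $-\partial_s\circ s$. So the quantum differential equations of $Y$ give
\begin{equation}\label{E second}
(m+1-\deg\phi)\,\Pi^m_\phi=\Pi^{m+1}_{(s-U)\phi},\qquad q_i\partial_{q_i}\Pi^m_\phi=\Pi^{m+1}_{p_i*\phi}.
\end{equation}
By the first equation, every $\Pi_\phi$ is a combination of the $\Pi^4_{\phi'}$ with coefficients in $\C[q^{\pm1},s]$. With $\mu=\deg-2$, the case $m=4$ reads
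\[
d\Pi^4=\Pi^4\circ(\mu-3)(s-U)^{-1}\Big(ds-\sum_i(p_i*)\,d\log q_i\Big).
\]
This is Dubrovin's second structure connection \cite{Du}. It is integrable, and regular singular at $s=\infty$. This proves convergence and continuation.

The connection has a logarithmic pole along $s=u(q)$, with residue $(\mu-3)\circ(e*)$, where $e$ is the idempotent belonging to $u$. The residue has rank one. Its nonzero eigenvalue is $-3$, because $\mu$ is skew-adjoint. So the holomorphic scalar solutions form a hyperplane. A complementary solution has leading term $(s-u)^{-3}(e,\cdot)$, and it is the sum of a meromorphic function and a holomorphic multiple of $\log(s-u)$. Let $\delta$ be the coefficient of this solution in $\Pi^4$. Then (1) holds. Since $(e,1)\neq0$, the coefficient of $\delta$ in $\partial_s^4\varpi$ has a pole of order exactly three, which gives (2).

Finally $\la\varpi,d\varpi\ra=0$, because $\mathcal C$ is a Lagrangian cone. The coefficient of $\log a$ in this equation says that $\la\delta,\varpi\ra/a$ is constant. If $\delta\neq0$ the constant is nonzero, since the derivatives of $\varpi$ span $V$.
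\end{proof}

Thus the conifold points are those with $\delta\neq0$. A frame adapted at such a point satisfies $\delta\in P\subset\delta^\perp$. In linear coordinates on $V/P$ the second derivatives of $\varpi$ lie in $P$, and their polar part is $\delta\,da^2/a$. Hence there is a constant multiple $t$ of $\la\delta,\varpi\ra$, unique up to sign, for which the Yukawa coupling is
\begin{equation}\label{E Yukawa}
\frac{dt^3}{t}+\text{holomorphic}.
\end{equation}
We also regard $t$ as a linear function on $V$.

\section{Certain invariants of the blowup}

Let $\mathsf h$ be an equation of $X$, and let $\C^*$ act on $\C$, with coordinate $\zeta$ and equivariant parameter $\lambda$. The blowup of $Y\times\C$ along $X\times\{0\}$ is the hypersurface
\[
W=\{x_0\mathsf h=x_1\zeta\}\subset\mathbb P_Y(\cO\oplus L)\times\C .
\]
Let $D_0,D_1$ be the equivariant classes of $\{x_0=0\}$ and $\{x_1=0\}$. Then
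\[
D_0+L=D_1+\lambda,\qquad D_0D_1=0 .
\]
The class $D_1$ is nef, and nonequivariantly $c_1(W)=D_1$. The fixed locus has two components.
\begin{itemize}
\item $Y=\{x_0=0\}$. Here $D_1=0$, and the normal bundle has Chern class $\lambda-L$.
\item $X=\{x_1=\zeta=0\}$. Here $D_0=0$, and the normal bundle has Chern roots $\lambda$ and $L-\lambda$.
\end{itemize}

A curve with image class $\beta$ in $Y$ and $D_1$-degree $k$ is given the Novikov weight $Q^\beta y^k$. So $\deg Q=0$ and $\deg y=1$. For a divisor class $D$, let $\hat D$ be the operator which multiplies the term of a curve class $\gamma$ by $D+z\,D\cdot\gamma$. For $\phi\in H^*(Y)$ put
\begin{equation}\label{E I}
I_\phi=\sum_{\beta}\sum_{k\geq0}Q^\beta y^k\,M_\beta\phi\;\frac{\Gamma_k(D_1+\lambda)}{\Gamma_{k-d}(D_0)\,\Gamma_k(D_1)} .
\end{equation}
Here we expand at $z=\infty$. All series in this section are homogeneous, so nothing is lost by setting $\lambda=1$, as we do after the next proof. Put
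\[
H_W=H^*_{\C^*}(W)|_{\lambda=1},\qquad\mathcal A=\C[[Q]][y^{\pm1}],\qquad\cT=H_W\otimes\mathcal A[[z]].
\]

\begin{proposition}\label{P W}
There is a point $\tau$ with $I_1=M^W_\tau1$. Identify the tangent space at $\ff=zI_1$ with $H_W[[z]]$ by $M^W_\tau$. Then:
\begin{enumerate}
\item the ancestor CohFT at $\tau$ and the operators $\hat D$ are defined over $\mathcal A$;
\item $I_\phi=M^W_\tau f_\phi$ for some $f_\phi\in\cT$;
\item the elements $f_\phi$ and $\hat D_1f_\phi$, with $\phi$ even, generate $\cT^{\ev}$ over $\mathcal A[[z]]$.
\end{enumerate}
\end{proposition}

\begin{proof}
In \eqref{E I}, replace $\sum Q^\beta M_\beta\phi$ by the big $J$-function of $Y$. Without the numerator, the result lies on the equivariant cone of $\mathbb P_Y(\cO\oplus L)$, by Brown's theorem \cite{Bro}. The factor $\C$ does not change the cone. The numerator is the quantum Lefschetz modification for the convex line bundle which cuts out $W$. So the modified series lies on the cone of $W$ \cite{CG,CCIT,KKP}. Differentiating at the origin of $H^*(Y)$, we see that the $I_\phi$ are tangent vectors at $zI_1$.

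The series $I_\phi$ is homogeneous of degree $\deg\phi$, and its coefficients are polynomial in $\lambda$. The terms with $k=0$ and $\beta\neq0$ are divisible by $D_0$. Hence $I_1=1+\tau/z+O(z^{-2})$, where $\tau$ is a $\C[[Q]]$-linear combination of equivariant divisor classes and of $y\cdot1$. By the string and divisor equations, the CohFT at $\tau$ is the CohFT at $0$ with the Novikov variables multiplied by units of $\C[[Q]]$.

The moduli spaces of stable maps to $W$ are proper over $\C$. So equivariant integrals over them belong to $\lambda^{-1}\C[\lambda]$. Their virtual dimension is $k$ plus a number which depends only on $(g,n)$. An integral with fixed insertions therefore vanishes for large $k$, uniformly in $\beta$. This proves (1).

The evaluation maps are proper, so the coefficients of $M^W_\tau$ are polynomial in $\lambda$. Thus $f_\phi$ is homogeneous, and each of its Novikov coefficients is polynomial in $\lambda$ and $z$. So it is polynomial in $y$, which proves (2).

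The exceptional divisor has class $L-D_1$, and $H^{\ev}(Y)\to H^{\ev}(X)$ is onto. Hence the classes $\phi$ and $D_1\phi$ generate $H^{\ev}_{\C^*}(W)$ over $\C[\lambda]$. As $f_\phi\equiv\phi$ modulo $(Q,y)$, part (3) follows from the graded Nakayama lemma over $\C[[Q]][y,\lambda,z]$.
\end{proof}

We set
\[
\nabla=y^{-1}\hat D_1,\qquad y=-\frac1{1+S},\qquad\kk=\mathrm{Frac}\,\mathcal A .
\]
So $\nabla$ is the quantum connection along $\partial_y$, and $\kk$ contains $\C(Q,S)$.

\section{Blowup correspondence in all genera}

\subsection{Correspondence}

For $f\in\cT$, restrict $M_\tau^Wf$ to $X$. Each Novikov coefficient is a rational function of $z$, which we now expand at $z=0$. Put
\[
\sP f=Q^{p/z}y^{L/z}\,\Delta_X^{-1}\,(M_\tau^Wf)|_X\in\cH_X,\qquad\ff_X=z\sP1,
\]
where $\Delta_X$ is the operator of (F3) for the normal bundle of $X$. The prefactor absorbs the Novikov variables of $X$.

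\begin{theorem}\label{T corr}
Over $\kk$ there is an orthogonal $\nabla$-invariant decomposition $\cT=\cT_X\oplus\cT_Y$ with the following properties.
\begin{enumerate}
\item The map $\sP$ kills $\cT_Y$. After extension of scalars it is an isometry of $\cT_X$ onto the tangent space of $\cL_X$ at $\ff_X$.
\item In a splitting $A_X\oplus A_Y$ of $\cT_X\oplus\cT_Y$, the mixed correlators of $W$ vanish. The correlators on $\cT_X$ are those of $X$ at $\ff_X$ in the splitting $\sP A_X$.
\item There is an invertible series $\mathsf G\in\C[y\partial_y][[z]]$, with constant term $c_0\in\C^*$, such that for even $\phi$
\begin{equation}\label{E P}
z\,\sP f_\phi=\mathsf G\big((1+S)\,\Pi_\phi(Q,S)\big),\qquad\sP\circ\nabla=(z\partial_y+1+S)\circ\sP .
\end{equation}
\item On $\cT_X/z\cT_X$ the only eigenvalue of $\nabla$ is $1+S$. On $\cT_Y/z\cT_Y$ it has the characteristic polynomial of $1+U(Q)$.
\end{enumerate}
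\end{theorem}

By (3), Lemma \ref{L degree} applies to $\ff_X$. The degree one part of $\ff_X$ is
\[
\varpi_*=c_0(1+S)\,\varpi(Q,S).
\]

\begin{proof}
We first work with formal series in $Q$ and $y$.

\step{Step 1: Localization.} We follow Givental's argument \cite{Gi1}; see \cite{CGT} for fixed loci of positive dimension. A fixed stable map consists of stable maps to $X\sqcup Y$, called vertices, and covers of closures of orbits. By virtual localization \cite{GP} a vertex contributes an invariant of $X\sqcup Y$, twisted by the inverse Euler class of the normal bundle. A node between a vertex and a cover contributes $1/(-\psi-\psi')$, where $\psi$ belongs to the vertex and $\psi'$ to the cover.

Consider a marking with the insertion $1/(z-\psi)$, and expand at $z=0$. If the marking lies on a vertex, then $\psi$ is nilpotent and only negative powers of $z$ occur. If it lies on a cover, then its cotangent class $\psi'$ is invertible and only nonnegative powers occur. In the second case, substituting $-\psi$ for $z$ gives exactly the factor for a node which joins the cover to a new vertex.

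Apply this to $\ff=zM_\tau^W1$, and let $\ff|$ denote its restriction to $X\sqcup Y$. Write $[\ff|]_+=z+\mathbf t(-z)$. Then $\mathbf t(\psi)$ is the sum of $\tau$ and of all genus zero tails which can be attached to a vertex. The negative part of $\ff|$ is the twisted genus zero one-point function at $\mathbf t$. So $\ff|$ lies on the twisted cone of $X\sqcup Y$. By differentiation, restriction maps $M^W_\tau H_W[[z]]$ to its tangent space. This map is an isometry by the localization formula, and it is bijective because it is so modulo $(Q,y)$.

Now localize $\la f_1,\ldots,f_n\ra_g$. Remove the genus zero tails which carry none of the $n$ markings. Replace each remaining maximal chain of covers and two-valent genus zero vertices by one edge or leg. We obtain a sum over stable graphs. The tails turn the vertices into twisted correlators at $\ff|$. By the observation above, the chains leading to the $i$-th marking sum to $[f_i|]_+$. The chains between two vertices sum to the part of \eqref{E two-point}, for $W$, with nonnegative powers of both $z$ and $w$. The series \eqref{E two-point} for the twisted theory has no such part. So the edge factor is $[\sE]_{++}$, where $\sE$ is the propagator from the standard twisted splitting to the restriction of $M^W_\tau H_W$.

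Thus restriction identifies the correlators of $W$ with the twisted correlators of $X\sqcup Y$, in corresponding splittings. Define $\cT_X$ and $\cT_Y$ by the two components. With (F1) and (F3) we get (1) and (2).

\step{Step 2: The $X$-part.} Let $G(x)\in\Q[[x,z]]$ satisfy $G(x)-G(x-z)=z\log(1-x)$ and $G(0)=0$. All its terms have total degree at least two. By (F3),
\[
\Delta_X^{-1}=c(z)(-1)^{-L/z}e^{-G(L)/z},\qquad\Gamma_k(L-1)=(-1)^ke^{(G(L+kz)-G(L))/z},
\]
where $c(z)\in\C[[z]]$ is invertible. Put $\mathsf G=c(z)\exp(-G(zy\partial_y)/z)$. Restrict \eqref{E I} to $X$, and write $k=d+j$ and $m=d+L/z$. We find
\[
\sP f_\phi=\mathsf G\sum_\beta Q^{\beta+p/z}\,\Gamma_d(L)\,M_\beta\phi|_X\sum_{j\geq0}\binom{m+j}{j}(-y)^{m+j}.
\]
The last sum is $(-y)^m(1+y)^{-1-m}=(1+S)S^{-1-m}$. This is the first formula of \eqref{E P}. The second holds because $D_1|_X=L-1$ and $-1/y=1+S$. The operator $z\partial_y$ raises degrees. By Lemma \ref{L degree}(1) it is therefore nilpotent on $\cT_X/z\cT_X$.

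\step{Step 3: The $Y$-part.} From \eqref{E I}, the relation $D_0D_1=0$ and the quantum differential equation of $Y$ we get
\[
\hat D_0\hat D_1f_\phi=(\hat D_1+1)(yf_\phi),\qquad
\hat Lf_\phi=\sum_\beta Q^\beta\prod_{c=0}^{d-1}(\hat D_0-cz)\,f_{U_\beta\phi}.
\]
On $\cT_Y/z\cT_Y$ these operators commute. Modulo $(Q,y)$ we see that $\hat D_0$ is invertible there, and that the $f_\phi$ give a basis. The first relation gives $\hat D_1+1=\hat D_0\nabla$. Hence $\hat L=\hat D_1+1-\hat D_0=\hat D_0(\nabla-1)$. Put $\tilde f_\phi=\hat D_0^{-\lfloor\deg\phi\rfloor}f_\phi$. Since $\deg U_\beta\phi=\deg\phi+1-d$, the second relation becomes $(\nabla-1)\tilde f_\phi=\tilde f_{U\phi}$. This proves (4).

\step{Step 4: Algebraicity.} The two characteristic polynomials in (4) are coprime over $\kk$. By the existence and uniqueness in Lemma \ref{L linear}(3), the decomposition is defined over $\kk$.
\end{proof}

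\subsection{Rationality}

Let $\V$ be the $\C(q,s)$-span of $\varpi$ and all its derivatives.

\begin{theorem}\label{T rational}
The space $\V$ has the same dimension as $V$, and the symplectic form takes rational values on it. For a rational frame $\fw$, all correlators at $\varpi$ in the splitting $A_\fw$ are rational on tangent vectors in $\V((z))$. In particular $F^\fw_g\in\C(q,s)$ for $g\geq2$.
\end{theorem}

\begin{proof}
We use the variables $(Q,S)$. An element of $\kk$ which is homogeneous under the scaling $(Q^\beta,S)\mapsto(\rho^dQ^\beta,\rho S)$ belongs to $\C(Q,S)$. Indeed, write it as a quotient of two elements of $\C[[Q]][S]$. It is then the quotient of their lowest homogeneous parts, and these are polynomials because $L$ is ample.

Consider the $\kk((z))$-space $\cH_\kk=\sP(\cT_X^{\ev})[z^{-1}]$. The pairing takes values in $\kk((z))$ on it. It is stable under differentiation in $Q$ and $S$, because $\cT$ is stable under the operators $\hat D$. Inverting $\mathsf G$ in \eqref{E P}, we see that $\cH_\kk$ contains the $\Pi_\phi$ and all their derivatives. Their mutual pairings are thus homogeneous elements of $\kk$, and so they are rational. As the derivatives of $\varpi$ span $V$, this proves the first assertion. It also shows that $\Pi_\phi\in z^{\deg\phi}\V$ and that $\cH_\kk=\V\otimes\kk((z))$.

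By the Feynman rule it is enough to treat one rational frame. We choose one which is invariant under scaling. The splitting $A_\fw$ at $\ff_X$ is defined over $\kk$, if we choose its odd part over $\kk$. Complete it by a splitting of $\cT_Y$ over $\kk$. By Proposition \ref{P W}(1) and Theorem \ref{T corr}(2), the correlators at $\ff_X$ with $n\geq1$ are defined over $\kk$. By Lemma \ref{L degree} the same holds at $\varpi_*$, and hence at $\varpi$. On scaling-homogeneous inputs these correlators are homogeneous, so they are rational. The case $n=0$ follows from \eqref{E dilaton}.
\end{proof}

\begin{remark}\label{R YY}
The propagator from a rational frame to a constant frame $\fw$ is homogeneous of degree two. So it has finitely many coefficients, and they are rational expressions in $q$, $s$ and the derivatives of $\varpi$. By Theorem \ref{T rational}, every $F^\fw_g$ with $g\geq2$ is a polynomial in these coefficients over $\C(q,s)$. This is finite generation. Differentiating the Feynman rule with respect to the propagator gives the holomorphic anomaly equations. We also see that the Gromov--Witten potentials converge, and that $F_g^\fw$ is meromorphic on the universal cover of $\cB$.
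\end{remark}

\section{The conifold gap}

Fix a point $o=(q_0,s_0)$, a branch of $\varpi$ near $o$, and a frame $\fw$ adapted at $o$. We assume that either $o\in\cB$, in which case we put $\delta=0$, or $o$ is a conifold point. In both cases $P\subset\delta^\perp$.

\subsection{Regular elements}

Let $\cO$ be the ring of holomorphic germs at $o$, and put $\cR=\cO((\rho))$. The substitution
\[
Q^\beta=\rho^dq^\beta,\qquad S=\rho s
\]
embeds $\mathcal A$ in $\cR$. This uses the polynomiality in $y$. Let $\mathscr K$ be the field generated by $\cR$ and, in the conifold case, by $\log(s-u)$.

By Theorem \ref{T rational} and its proof, Theorem \ref{T corr} and Lemma \ref{L degree} are algebraic statements over $\kk$ about the space $\V\otimes\kk((z))$. So they remain true over $\mathscr K$. We identify $\V\otimes\mathscr K$ with $V\otimes\mathscr K$ by analytic continuation, using $\Pi_\phi(Q,S)=\rho^{-1}\Pi_\phi(q,s)$. We identify $\cT_X^{\ev}$ with its image $T\subset V\otimes\mathscr K((z))$.

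We call an element or a splitting {\bf regular} if it is defined over $\cR$, that is, if it comes from $\cT_\cR=H_W\otimes\cR[[z]]$. By Proposition \ref{P W}(1), the correlators of regular elements in a regular splitting belong to $\cR$. By Proposition \ref{P W}(3), formula \eqref{E P} and Lemma \ref{L periods}(1),
\begin{equation}\label{E holomorphic}
(\gamma,\sP f)\in\cR((z))\qquad\text{for }\gamma\in\delta^\perp\text{ and }f\text{ regular}.
\end{equation}
Put $\Lambda=T\cap(P\otimes\mathscr K((z)))$. Let $\Lambda_0$ be the $\cR$-module $z(P\cap\varpi^\perp)\oplus z^2\pp$.

\begin{lemma}\label{L regular}
\begin{enumerate}
\item $\Lambda_0$ lies in $A_\fw$ and generates $\Lambda$ over $\mathscr K[[z]]$. Its elements are regular, and it maps isomorphically onto a direct summand of $\cT_\cR/z\cT_\cR$.
\item Suppose that $f\in T$ is congruent modulo $P\otimes\mathscr K((z))$ to an element of $\delta^\perp\otimes\cR((z))$. Then $f+l$ is regular for some $l\in\Lambda$.
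\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline\sP$ be the even part of $\sP$, taken modulo $P$. By \eqref{E holomorphic}, \eqref{E Hodge} and Lemma \ref{L degree}(1), and since $\la\pp,\varpi\ra$ is a unit, it maps $\cT_\cR$ into
\[
\overline T=\cR\,z^{-1}\varpi\ \oplus\ (V/P)\otimes\cR[[z]] .
\]
The image contains $z^{-1}\ff_X$ and the first derivatives of $\ff_X$. As $\varpi$ modulo $P$ is a coordinate system at $o$, these generate $\overline T$. So $\overline\sP$ is a split surjection onto $\overline T$.

The lattice $T$ is self-dual. Hence $\Lambda$ is the lattice in $P\otimes\mathscr K((z))$ dual to $\overline T$, and this lattice is freely generated by a basis of $\Lambda_0$. Clearly $\Lambda_0\subset\mathcal P_\fw$. The inclusion of $\Lambda_0[[z]]$ in $\cT$ is the adjoint of $\overline\sP$, so it is a split injection over $\cR$. This proves (1).

In (2), the functional $(f,\cdot)$ takes values in $\cR[[z]]$ on $\ker\overline\sP\subset\cT_\cR$. This follows from \eqref{E holomorphic}, because $P$ is isotropic. The kernel is a direct summand, so on it the functional agrees with $(f',\cdot)$ for some regular $f'$. Then $f'-f$ is orthogonal to the kernel, and so it lies in $\Lambda$.
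\end{proof}

\begin{lemma}\label{L no edges}
Let $A$ be a splitting of $\cT$ which contains $\Lambda_0$, and let $A_Y$ be a splitting of $\cT_Y$. Consider the Feynman rule from $A_\fw\oplus A_Y$ to $A$, with legs whose $X$-components have degree at least one. Then every graph with an edge at an $X$-vertex contributes zero.
\end{lemma}

\begin{proof}
By Theorem \ref{T corr}(2), each vertex is an $X$-vertex or a $Y$-vertex. By Lemma \ref{L linear}(1), both factors of the propagator lie in
\[
\Lambda^\perp=\Lambda\oplus H^3(X)[[z]]\oplus\cT_Y .
\]
So each half-edge at an $X$-vertex has degree at least $3/2$. Such a vertex vanishes by Lemma \ref{L degree}(2).
\end{proof}

\subsection{Vanishing of the subleading poles}

\begin{theorem}\label{T shape}
If $o\in\cB$, then $F_g^\fw$ is holomorphic at $o$ for all $g\geq1$. If $o$ is a conifold point, there are constants $b_g$ such that $F_1^\fw-b_1\log t$ and $F^\fw_g-b_gt^{2-2g}$, for $g\geq2$, are holomorphic at $o$.
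\end{theorem}

\begin{proof}
Let $\xi$ be a holomorphic vector field at $o$. In the conifold case assume that $\xi t=0$. By Lemma \ref{L periods}, $\xi\varpi$ is holomorphic and takes values in $\delta^\perp$. The line $\pp$ is complementary to $\varpi^\perp$. So by \eqref{E Hodge} and Lemma \ref{L degree}(1) there is $c\in\mathscr K$ with $\xi\varpi+cz\pp\in T$, where we have fixed a generator of $\pp$. By Lemma \ref{L regular}(2) we obtain a regular element
\[
f=\xi\varpi+(\text{terms of degree at least two})\in T .
\]
By Lemmas \ref{L regular}(1) and \ref{L linear}(2) there is a regular splitting $A$ containing $\Lambda_0$. Lemma \ref{L no edges}, Lemma \ref{L degree}(2) and \eqref{E derivative} give
\[
\la f\ra_g^A=\la f\ra_g^{A_\fw}=\big(c_0(1+\rho s)/\rho\big)^{1-2g}\,\xi F_g^\fw(\varpi(q,s)).
\]
The left side belongs to $\cR$. Hence $\xi F^\fw_g\in\cO$. This proves the first assertion.

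In the conifold case, complete $t$ to linear coordinates $(t,x_1,x_2,\ldots)$ on $V/P$. All the derivatives $\partial F^\fw_g/\partial x_i$ are holomorphic. So $F^\fw_g$ is the sum of a holomorphic function and a possibly multivalued function $\varphi(t)$. By homogeneity $t\varphi'+(2g-2)\varphi$ is holomorphic. Solving this equation gives the second assertion.
\end{proof}

\subsection{The leading coefficient}

We use one known integral. For $g\geq2$,
\begin{equation}\label{E KN}
\int_{\om_g}\exp\Big(\sum_{k\geq1} s_k\kappa_k\Big)=-\frac{B_{2g}}{2g(2g-2)}
\qquad\text{if}\quad\exp\Big(-\sum_{k\geq1} s_kz^k\Big)=\sum_{k\geq0}(2k+1)!!\,z^k .
\end{equation}
This is the free energy of the Bessel curve, computed by Iwaki--Koike--Takei \cite{IKT}. For the form with $\kappa$-classes see Kazarian--Norbury \cite{KN}, whose series is obtained by $z\mapsto-z$. For example, when $g=2$ the left side is
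\[
-105\la\tau_4\ra+45\la\tau_2\tau_3\ra-\tfrac92\la\tau_2^3\ra=-\tfrac{105}{1152}+\tfrac{45\cdot29}{5760}-\tfrac{63}{480}=\tfrac1{240}.
\]

\begin{theorem}\label{T coefficient}
We have $b_1=-\frac1{12}$, and $b_g=\frac{B_{2g}}{2g(2g-2)}$ for $g\geq2$.
\end{theorem}

\begin{proof}
Put $\epsilon=S-\rho u(q)$. Taylor expansion embeds $\cR$ in $\K[[\epsilon]]$, where $\K$ is an algebraically closed field of constants for $\partial_S$. In this proof ``regular'' means defined over $\K[[\epsilon]]$. A prime denotes $\partial_S$. Since $y'=y^2$, we put
\[
\mathsf D=y^2(\nabla-1-S),\qquad\text{so that}\qquad\sP\circ\mathsf D=z\partial_S\circ\sP .
\]
Let $\eta\in\K^*$ be the value of $y^2$ at $\epsilon=0$, and write $t(\varpi_*)=c\epsilon+O(\epsilon^2)$ with $c\in\K^*$.

\step{Step 1: The colliding summand.} By Theorem \ref{T corr}(4) and Lemma \ref{L linear}(3) there is a regular decomposition $\cT=\cT_c\oplus\cT_r$, where $\cT_c$ belongs to the eigenvalues $1+S$ and $1+\rho u$. After inverting $\epsilon$ we have $\cT_c=\cT_X\oplus\cT_u$, and $\cT_u$ has rank one. Apply Proposition \ref{P rank one} to the CohFT of $W$ over the algebraic closure of $\kk$. We get a generator $\se$ of $\cT_u$. Let $\mathsf b(f)$ be the coefficient of $\se$ in $f$, and put $w=\mathsf b(1)$. Then
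\begin{equation}\label{E b}
\mathsf b(\mathsf Df)=(z\partial_S-y^2\epsilon)\,\mathsf b(f).
\end{equation}

Inside $\cT_c^{\ev}$, the regular elements of $\Lambda^\perp$ modulo those of $\Lambda$ form a free module of rank one, by Lemma \ref{L regular}(1). It has a perfect pairing, and it becomes $\cT_u$ when $\epsilon$ is inverted. As $P$ is constant, $\nabla$ acts on it. The operator $z^{-1}(\nabla-1-\rho u)$ is then a connection on it without poles. The image of $\se$ is a flat section of norm one, and hence a generator. So there is a regular element
\[
\tilde\se\in\se+\Lambda .
\]
On $\Lambda^\perp$ we have $\mathsf b=(\tilde\se,\cdot)$. Therefore $\mathsf b$ takes regular values on the regular elements of $\Lambda^\perp$.

\step{Step 2: Cancellation of poles.} Choose a regular splitting $A=A_c\oplus A_r$ with $A_c$ containing $\Lambda_0$ and $\tilde\se$. Compare it with $A_\fw\oplus\la\se\ra\oplus A_r$. In the latter splitting all correlators which mix the three summands vanish, by Theorem \ref{T corr}(2) and Proposition \ref{P split}. The propagator lies in $\cT_c\widehat\otimes\cT_c$ and is orthogonal to $\Lambda$. So its $\se\otimes\se$-component is computed by pairing with $\tilde\se\otimes\se$. By \eqref{E prop} the result is zero, since $(\tilde\se,\se)=1$.

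Together with Lemma \ref{L no edges}, this shows that no graph with an edge contributes to $\la\mathsf Dv\ra^A_g$, where $v$ is the $\cT_c$-component of $1$. The $X$-component of $\mathsf Dv$ is $\ff_X'$, and its $\se$-coefficient is $zw'-y^2\epsilon w$. The multiple of $w$ contributes nothing, by the string equation. Hence
\begin{equation}\label{E cancel}
\big(F^\fw_g(\varpi_*)+F_g^{pt}(w)\big)'=\la\mathsf Dv\ra_g^A\in\K[[\epsilon]],\qquad g\geq1 .
\end{equation}

\step{Step 3: The leading poles of $w$.} Extend $t$ linearly over $z$ to $V((z))$, and put $\ell=t(\ff_X)$. By \eqref{E holomorphic}, $\ell$ is a regular series of the form $t(\varpi_*)+O(z)$. The regular element
\[
f=z\ell'\cdot1-\ell\cdot\mathsf D1
\]
satisfies $t(\sP f)=0$. So $\sP f$ takes values in $\delta^\perp$, and by \eqref{E holomorphic} it is regular modulo $\delta$. By Lemma \ref{L regular}(2), the $X$-component of $f$ is regular up to an element of $\Lambda$. Subtracting this regular element from $f$, we get a regular element of $\Lambda^\perp$ with the same value of $\mathsf b$. By Step 1, $r=\mathsf b(f)$ is regular. By \eqref{E b},
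\[
y^2\epsilon\,\ell\,w=r+z(\ell w'-\ell'w).
\]
Solving this equation order by order in $z$ gives
\begin{equation}\label{E w}
w_k=\alpha_k\epsilon^{-2k-2}+O(\epsilon^{-2k-1}),\qquad\eta\,\alpha_{k+1}=-(2k+3)\,\alpha_k .
\end{equation}
Thus $\alpha_k=(-1)^k(2k+1)!!\,\eta^{-k}\alpha_0$.

\step{Step 4: Normalization.} The value of $(v,\mathsf D^3v)$ at $z=0$ is regular. Its $X$-part is the Yukawa coupling at $\varpi_*$ evaluated three times on $\varpi_*'$. By \eqref{E Yukawa} this is $c^2/\epsilon+O(1)$. By \eqref{E b} its $\cT_u$-part is
\[
w_0^2(-y^2\epsilon)^3=-\alpha_0^2\eta^3/\epsilon+O(1).
\]
Therefore $\alpha_0^2\eta^3=c^2$, and in particular $\alpha_0\neq0$.

For $g=1$ we get $F_1^{pt}(w)'=\frac1{12\epsilon}+O(1)$. So \eqref{E cancel} gives $b_1=-\frac1{12}$. For $g\geq2$, the integral in \eqref{E point} is a polynomial in the $w_k/w_0$, homogeneous of weight $3g-3$ when $w_k/w_0$ has weight $k$. By \eqref{E w} and \eqref{E KN}, the leading term of $F_g^{pt}(w)$ is
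\[
-\frac{B_{2g}}{2g(2g-2)}\,(\alpha_0\epsilon^{-2})^{2-2g}(\eta\epsilon^2)^{3-3g}
=-\frac{B_{2g}}{2g(2g-2)}\,(c\epsilon)^{2-2g}.
\]
The coefficient of $\epsilon^{2-2g}$ in $F_g^\fw(\varpi_*)$ is $b_gc^{2-2g}$. By \eqref{E cancel} the two terms cancel. This proves the theorem, and with it Theorem \ref{T B}.
\end{proof}

\end{document}
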